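\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}

\title{Edge slides mix rapidly on maps of every topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random walk on maps with $n$ edges, $v$ vertices and $f$ faces that slides one end of an edge along a neighbouring edge. We prove that it mixes in time polynomial in $n$, uniformly in $v$ and $f$. In particular the genus may grow with the size in any way. Flips of triangulations are recovered as a degenerate case. The proof uses no enumeration of maps of given genus. It combines a continuous cut-and-slide operation with a sharp correlation inequality for three consecutive edges.
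\end{abstract}

\section{Introduction}

\textbf{Context.}
Maps are graphs drawn on closed oriented surfaces (Section \ref{sec:def} contains the definitions). Maps with given numbers of edges, vertices and faces are counted by a quadratic recurrence of Carrell and Chapuy \cite{CC}, and triangulations by one of Goulden and Jackson \cite{GJ}. Both recurrences hold in every genus. Louf \cite{Louf} explained their planar cases by opening a map along a path and closing it again with a shift. An operation of the same kind had been used by Bettinelli \cite{Bet}.

The smallest operation of this kind is the \emph{slide}: one end of an edge travels along the next edge. Any two maps with the same numbers of edges, vertices and faces are related by slides, which is essentially the classification of surfaces. The quantitative question is whether random slides produce a uniform map in polynomial time, or whether the set of maps has bottlenecks. Local dynamics of this type have been used to simulate random surfaces since the 1980s \cite{KKM}.

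The published bounds that we know of concern planar objects or a fixed genus. For triangulations of a convex polygon see \cite{MT,EF,AFST}. On the sphere, Budzinski \cite{Bud} proved a lower bound of order $n^{5/4}$ for flips of triangulations and conjectured a polynomial upper bound. Caraceni and Stauffer \cite{CS} proved a polynomial bound for planar quadrangulations, and Caraceni \cite{Car} proved one for edge rotations on planar maps. These two proofs rely on the growth of trees. Gross and \v{S}arkovi\'c \cite{GS} treated gluings of a single polygon in fixed genus, with an exponent that increases with the genus.

\textbf{Contributions of this article.}
We prove that the slide walk on maps with $n$ edges, $v$ vertices and $f$ faces has relaxation time $O(n^{16})$, with an absolute constant (Theorem \ref{main}). The three parameters are arbitrary. The statement therefore covers planar maps, one-faced maps, maps whose genus is proportional to their size, and everything in between. Letting the number of vertices become very large, we deduce a polynomial bound for flips of triangulations that is also uniform in the genus (Theorem \ref{tri}).

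We give lengths to the corners of a map and insert its edges one at a time. Each new edge either cuts a face in two or joins two faces. The history of the face lengths is a weighted graph, which we call the diagram. The rest of the map is encoded by independent angles, and these are changed by cutting the map along a closed curve and sliding one side against the other. It remains to mix the diagram. We do this by resampling two consecutive insertions at a time. The main local fact is that two overlapping resamplings have correlation at most $1/2$.

\textbf{Comments and related works.}
Our diagrams are the tropical covers of Cavalieri, Johnson and Markwig \cite{CJM}, and their relation with metric ribbon graphs appears in \cite{Joh}. Deducing a spectral gap from the angles between pairs of projections is a method of Dymara and Januszkiewicz \cite{DJ}, developed by Kassabov \cite{Kas}. For chains with a linear structure, the threshold $1/2$ was identified by Leake, Lindberg and Oveis Gharan \cite{LLO}.

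Two things are specific to maps. The first is that diagrams meet this threshold exactly. We were led to expect this by the Hodge index theorem on two-dimensional Hurwitz spaces, but our proof is a direct computation. The second is that the lengths of the vertices and of the faces must both be allowed to change. The matrix of angles is then an affine Cartan matrix, which is singular, so the criteria above do not apply. We overcome this by exploiting a strict inequality at one end of the diagram.

We have not tried to optimize the exponents. We do not treat non-orientable surfaces or general prescribed degrees, and we do not give a bijective proof of the recurrences of \cite{CC,GJ}.

\textbf{Structure of the paper.}
The results are stated in Section \ref{sec:def}. Section \ref{sec:op} introduces diagrams and proves a spectral gap for them, using three lemmas that are proved in Section \ref{sec:proofs}. Theorem \ref{main} is deduced in Section \ref{sec:main}, and Theorem \ref{tri} in Section \ref{sec:tri}.

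\section{Definitions and main results}\label{sec:def}

\begin{definition}
A \textbf{map} is a finite connected multigraph with a cyclic order of the half-edges around each vertex, considered up to isomorphism. It determines an embedding in a closed oriented surface of genus $g$. If it has $v$ vertices, $n$ edges and $f$ faces, then $v-n+f=2-2g$. A \textbf{corner} is the sector between two consecutive half-edges around a vertex. A map is \textbf{rooted} if one half-edge is distinguished.

We write $\cM(v,n,f)$ for the set of maps with these parameters, and $\pi$ for the probability measure on it proportional to $1/|\Aut M|$.
\end{definition}

Thus $\pi$ is the law of a uniform rooted map whose root is forgotten. It is also the law of a uniform map with numbered and oriented edges, once these decorations are forgotten.

\begin{definition}
Let $h$ be a half-edge, let $p$ be the half-edge that follows $h$ around its vertex, and let $q$ be the other half of the edge of $p$. The \textbf{forward slide} of $h$ detaches $h$ and reinserts it just after $q$. If $h\in\{p,q\}$, it does nothing. The \textbf{backward slide} is defined in the same way for the reversed cyclic orders.

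At each step, the \textbf{slide walk} stays put with probability $1/2$. Otherwise it slides a uniform half-edge in a uniform direction.
\end{definition}

A backward slide undoes a forward slide, so the walk is reversible for $\pi$. Slides are self-dual. Indeed, let $\sigma$ be the rotation around the vertices and $\alpha$ the edge involution. The forward slide of $h$ changes the face permutation $\alpha\sigma$ by moving $q$ from just after $h$ to just before $\alpha(h)$. This is a backward slide in the dual map. In particular slides preserve $v$, $n$ and $f$.

For a reversible chain $(M_0,M_1,\dots)$ started from its stationary law, put $\cE(F)=\frac12\E[(F(M_1)-F(M_0))^2]$. The \textbf{relaxation time} is the least $\tau$ such that $\Var F\le\tau\,\cE(F)$ for all $F$. For a lazy chain, the total variation mixing time is at most $\lceil\tau\log(4/\pi_{\min})\rceil$, where $\pi_{\min}$ is the smallest stationary probability \cite[Chapter 12]{LP}. Throughout, $C$ denotes an absolute constant whose value may change.

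\begin{thm}\label{main}
Let $n\ge2$, and let $v,f$ be such that $\cM(v,n,f)$ is not empty. The slide walk on $\cM(v,n,f)$ has relaxation time at most $Cn^{16}$ and mixing time at most $Cn^{17}\log n$.
\end{thm}

\begin{rem}
Under Tutte's bijection, maps become bicoloured quadrangulations and corners become edges. A slide becomes the flip of an edge that separates two distinct quadrangles. So Theorem \ref{main} is also a theorem about flips of bipartite quadrangulations of any genus, with any numbers of black and white vertices.
\end{rem}

A \textbf{triangulation} is a map whose faces all have degree $3$. Loops and multiple edges are allowed. The \textbf{flip walk} on rooted triangulations stays put with probability $1/2$, and otherwise picks a uniform edge. If this edge borders two distinct triangles, it is replaced by the other diagonal of their union. If it was the root edge, the new diagonal becomes the root edge, with a uniform orientation. The uniform measure is reversible.

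\begin{thm}\label{tri}
For $k\ge2$ and $0\le g\le(k+1)/2$, the flip walk on rooted triangulations of genus $g$ with $2k$ faces has relaxation time at most $Ck^{52}$ and mixing time at most $Ck^{53}\log k$.
\end{thm}

In both theorems the bound on the mixing time follows from the bound on the relaxation time, since there are at most $(2n)!$ rooted maps with $n$ edges. We will need the following classical fact.

\begin{lem}\label{connected}
Any two maps of $\cM(v,n,f)$, with vertices numbered from $1$ to $v$, are related by slides.
\end{lem}

\begin{proof}
Suppose that vertex $1$ has a neighbour $w\ne1$ of degree larger than $1$. Choose an edge between them and slide all the other half-edges of $w$ along it. After repeating this, the map consists of loops and pendant edges attached to vertex $1$. A half-edge can pass a pendant edge in two slides, so the pendant edges can be placed anywhere and ignored.

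If two loops $a,b$ alternate around the vertex, they form a submap with one face. Slide all the other half-edges along this face into a single corner. This creates a block $abab$. A half-edge can pass such a block in four slides, so the block can be ignored as well.

When no two remaining loops alternate, they form the dual of a tree. By duality and the first paragraph, we can turn them into the dual of a star. We have reached a normal form with $v-1$ pendant edges, $g$ blocks and $f-1$ other loops.
\end{proof}

In particular the slide walk is irreducible, and we may assume from now on that $n\ge3$.

\section{The operations}\label{sec:op}

In this section we define diagrams and the operations that resample them. We fix $v,n,f$.

\subsection{Configurations}

\begin{definition}
A \textbf{configuration} consists of $v$ numbered oriented circles and $n$ numbered \textbf{chords}. The circles have lengths $\ell_i\in\{\frac12,\frac32,\frac52,\dots\}$, with total length
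\[\Lambda=4n^2+v/2\le5n^2 .\]
A chord is an unordered pair of points of the circles, called its \textbf{ends}, and the $2n$ ends are distinct. We require that shrinking each circle to a vertex gives a map $M\in\cM(v,n,f)$. The corners of $M$ are then arcs of the circles, and have lengths.

We give configurations the probability measure $\mathbb P$ proportional to $\prod_i\ell_i^{-1}$, with respect to the counting measure on $(\ell_i)$ and the Lebesgue measure on the chords.
\end{definition}

Expectations $\E$, norms and scalar products refer to $\mathbb P$ until the end of Section \ref{sec:main}. The half-integers will matter in Lemma \ref{ends}.

\begin{lem}\label{law}
The law of $M$ is within a factor $8$ of $\pi$. The same holds for $M$ with numbered and randomly oriented edges, compared with the uniform law. Given the numbered map and $(\ell_i)$, each corner is shorter than $\varepsilon$ with probability at most $4n\varepsilon$.
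\end{lem}

\begin{proof}
A fully numbered and oriented map with degrees $d_i$ has mass proportional to $\sum_{(\ell_i)}\prod_i\ell_i^{d_i-1}/(d_i-1)!$. Write $\ell_i=m_i+\frac12$, so that $\sum m_i=4n^2$. We have
\[\binom{m_i}{d_i-1}\le\frac{\ell_i^{d_i-1}}{(d_i-1)!}\le\binom{m_i+d_i-1}{d_i-1}.\]
So the mass lies between $\binom{4n^2+v-1}{2n-1}$ and $\binom{4n^2+2n-1}{2n-1}$. The ratio of these bounds is at most $(1+\frac{2n}{4n^2-2n})^{2n}<8$.

Given the map and $(\ell_i)$, the corners around vertex $i$ are uniform on the simplex of sum $\ell_i\ge\frac12$. This gives the last claim.
\end{proof}

\subsection{Diagrams and twists}

Fix $0\le t\le n$. Travel along the circles in the positive direction, and on reaching an end of one of the chords $1,\dots,t$, jump to its other end and continue. The closed trajectories are the \textbf{circles at time $t$}. They are the faces of the spanning submap formed by the first $t$ edges.

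If the ends of chord $t$ lie on two different circles at time $t-1$, these merge, and we call step $t$ a \textbf{join}. Otherwise one circle is divided in two, and we call step $t$ a \textbf{cut}.

\begin{definition}
The \textbf{diagram} $\Delta$ is the directed graph whose nodes are $v$ numbered sources, the steps $1,\dots,n$, and $f$ sinks. Each circle gives an edge of $\Delta$, called a \textbf{tube}. It goes from the node that creates the circle to the node that destroys it, and it carries the length of the circle. A tube is \textbf{inner} if both its endpoints are steps.

Consider an inner tube created at step $t$. A \textbf{twist} along it rotates, along this circle and by a common amount, all the ends of the chords $t+1,\dots,n$ that lie on it.
\end{definition}

A twist is our cut-and-slide operation. The map is cut along a face of the submap formed by the first $t$ edges, and is glued back after a shift.

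\begin{lem}\label{twists}
The law of $\Delta$ is proportional to the product of the lengths of the inner tubes. The reference measure is the counting measure on $(\ell_i)$ times, for each cut, the Lebesgue measure on the length of the shorter piece.

Given $\Delta$, the configuration is determined, up to rotations of the $v$ initial circles, by one angle for each inner tube. These angles are independent and uniform. A twist shifts the angle of its tube and changes neither $\Delta$ nor the other angles.
\end{lem}

\begin{proof}
Give each circle a base point when it is created. For a piece of a cut, take its unique new jump. For a join, order the two inputs by a rule depending only on the diagram so far, and take the jump from the first to the second. Give each circle a marked point when it is destroyed. For a join, take the end of the chord that lies on it. For a cut, take the origin of the shorter arc. The angle of a tube is the position of the marked point relative to the base point.

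Given the first $t-1$ chords, choosing chord $t$ amounts to choosing the circles that it destroys, their angles, and the length of the shorter piece if it is a cut. This correspondence preserves Lebesgue measure. Each destroyed circle thus contributes its length, and for the initial circles this cancels the factor $\ell_i^{-1}$. Connectivity and the number of faces can be read from $\Delta$.

Finally, a twist acts on the later chords by an automorphism of the family of circles at time $t$. It carries along the base points and marked points of all later circles.
\end{proof}

\begin{definition}
Let $I$ be a set of two or three consecutive steps. The \textbf{filling} of $I$ is the subgraph of $\Delta$ induced by $I$. The tubes with exactly one endpoint in $I$ are its \textbf{legs}. The \textbf{outline} $\Delta/I$ is obtained by contracting each connected component of the filling to one node, on which we record only its number of steps.
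\end{definition}

The legs can be told apart in the outline. The incoming ones are distinguished by the past, and the outgoing legs of a component almost surely have different lengths. A filling has at most one cycle. If it has one, its lengths depend on one real parameter once the legs are fixed.

\begin{lem}\label{filling}
Given $\Delta/I$, each compatible filling has weight proportional to the product of the lengths of its tubes, legs excluded. For fillings with a cycle, this weight is a density with respect to the length of any one tube of the cycle. The fillings of two disjoint sets of steps are independent given the diagram in which both are contracted.
\end{lem}

\begin{proof}
Use Lemma \ref{twists}, and condition on the steps before $I$. We replace the lengths chosen by the cuts of $I$ with other coordinates: the lengths of all but one of the outgoing legs of each component, and the length of one tube of the cycle if there is one. Each system of coordinates is obtained from the other by additions and subtractions, so the Jacobian is $1$.

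The steps after $I$ see only the outgoing legs. Connectivity and the number of sinks can be read from the outline. Hence the weight is the stated product times a function of the outline. For two disjoint sets of steps it factorizes in the same way.
\end{proof}

\subsection{Resampling the diagram}

Let $\cH$ be the space of square-integrable functions of $\Delta$ that are invariant under renumbering the sources. We define $n+1$ orthogonal projections of $\cH$.
\begin{itemize}
\item For $1\le t\le n-1$, $P_t$ is the conditional expectation given $\Delta/\{t,t+1\}$.
\item If step $1$ is a join, $P_0$ averages over the lengths of its two inputs, keeping their sum and the rest of $\Delta$. Otherwise it does nothing.
\item If step $n$ is a cut, $P_n$ averages over the lengths of its two outputs, keeping their sum and the rest of $\Delta$. Otherwise it does nothing.
\end{itemize}
By Lemma \ref{twists}, the last two averages are uniform. Put $D_t=1-P_t$. By Lemmas \ref{twists} and \ref{filling}, $D_t$ and $D_u$ commute when $|t-u|\ge2$.

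\begin{prop}\label{gap}
For all $G\in\cH$, we have $\Var G\le Cn^7\sum_{t=0}^n\|D_tG\|^2$.
\end{prop}

This rests on three lemmas, which are proved in Section \ref{sec:proofs}.

\begin{lem}\label{bulk}
For $1\le t\le n-2$, we have $\langle D_tG,D_{t+1}G\rangle\ge-\frac12\|D_tG\|\,\|D_{t+1}G\|$.
\end{lem}

Define a function $\kappa$ of the diagram as follows. Suppose that step $1$ is a join and that step $2$ destroys the circle it creates. Then $\kappa=\min(\frac12,y)/\Lambda$, where $y$ is the length of the shortest circle created by step $2$. In all other cases $\kappa=0$.

\begin{lem}\label{ends}
For $t=0$ and $t=n-1$, we have $\langle D_tG,D_{t+1}G\rangle\ge-\frac1{\sqrt2}\|D_tG\|\,\|D_{t+1}G\|$. Moreover
\begin{equation}\label{strict}
\|D_0G\|^2+2\langle D_0G,D_1G\rangle+\tfrac12\|D_1G\|^2\ge\E\big[\kappa\,(D_0G)^2\big].
\end{equation}
\end{lem}

\begin{lem}\label{fixed}
Let $G\in\cH$ be fixed by $P_2,\dots,P_n$. On the event that step $1$ is a join, $G$ depends only on $(\ell_i)$ and on the map with numbered vertices and marked first edge. If $G$ is fixed by all of $P_0,\dots,P_n$, then it is constant.
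\end{lem}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $\cL=\sum_{t=0}^nD_t$. Put $x_t=\|D_tG\|$ for $0<t<n$, and $x_t=\sqrt2\,\|D_tG\|$ for $t\in\{0,n\}$. By Lemmas \ref{bulk} and \ref{ends},
\[Q_t:=\tfrac12(x_t^2+x_{t+1}^2)+2\langle D_tG,D_{t+1}G\rangle\ge\tfrac12(x_t-x_{t+1})^2 .\]
Non-adjacent projections commute, so
\begin{equation}\label{bochner}
\|\cL G\|^2=\sum_{t=0}^{n-1}Q_t+2\sum_{u\ge t+2}\|D_tD_uG\|^2 .
\end{equation}
All the terms are nonnegative. This controls the differences of the $x_t$, and we still need to control one of them.

First consider $\cL'=\sum_{t\ge2}D_t$. The same expansion gives
\[\|\cL'G\|^2\ge\tfrac12x_2^2+\tfrac12\sum_{t=2}^{n-1}(x_t-x_{t+1})^2 .\]
By the Cauchy--Schwarz inequality, $\langle G,\cL'G\rangle\le\sum_{t\ge2}x_t^2\le2n^2\|\cL'G\|^2$ for all $G$. So the spectrum of $\cL'$ avoids $(0,1/(2n^2))$.

Let $\xi=D_0G$, and let $\bar\xi$ be its projection on the kernel of $\cL'$. By what we just proved and by \eqref{bochner},
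\[\|\xi-\bar\xi\|^2\le2n^2\sum_{t\ge2}\|D_tD_0G\|^2\le n^2\|\cL G\|^2 .\]
The function $\xi$ vanishes unless step $1$ is a join. Multiplication by the indicator of this event commutes with $P_2,\dots,P_n$, so the same is true of $\bar\xi$.

Condition on the data on which $\bar\xi$ depends according to Lemma \ref{fixed}. The edges other than the first are uniformly numbered. As the map is connected, the second edge shares a vertex with the first with probability at least $1/n$. In that case step $2$ destroys the circle created by step $1$. Each of the one or two circles it creates contains a corner determined by the numbered map. By Lemma \ref{law}, these corners all have length at least $1/(16n)$ with probability at least $1/2$, and then $\kappa\ge1/(80n^3)$. Hence
\[\frac{\|\bar\xi\|^2}{160n^4}\le\E[\kappa\bar\xi^2]\le2\E[\kappa\xi^2]+2\|\xi-\bar\xi\|^2\le2Q_0+2n^2\|\cL G\|^2 ,\]
where we used $\kappa\le1$ and \eqref{strict}.

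It follows that $x_0^2\le Cn^6\|\cL G\|^2$. Since $(x_t-x_0)^2\le2n\|\cL G\|^2$ for all $t$, we obtain $\langle G,\cL G\rangle\le Cn^7\|\cL G\|^2$. So the spectrum of $\cL$ avoids $(0,1/(Cn^7))$. By Lemma \ref{fixed}, its kernel consists of the constants.
\end{proof}

\section{Proofs}\label{sec:proofs}

We begin with a standard fact about two projections.

\begin{lem}\label{angle}
Let $P,P'$ be two conditional expectations on a probability space, and let $0<c<1$. Assume that one of the quadratic forms
\[B(\phi,\gamma)=\E[2\phi\gamma-c\phi^2-c\gamma^2],\qquad B'(\phi)=\|P'\phi\|^2-c^2\|\phi\|^2 ,\]
defined for $\phi=P\phi$ and $\gamma=P'\gamma$, is nonpositive on some hyperplane. Then, for all $G$,
\[\langle G-PG,G-P'G\rangle\ge-c\,\|G-PG\|\,\|G-P'G\| .\]
\end{lem}

\begin{proof}
The form is positive at $\phi=\gamma=1$, and centred functions are orthogonal to this vector for the form. If it were positive at centred functions, it would be positive definite on a plane, which meets the hyperplane. So it is nonpositive on centred functions. In both cases we get $|\langle\phi,\gamma\rangle|\le c\|\phi\|\|\gamma\|$ for centred $\phi,\gamma$.

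We may take $G$ centred and of norm $1$. The result is clear if $PG$ or $P'G$ is zero. Otherwise let $\alpha$, $\beta$, $\theta$ be the angles between $G$ and $PG$, between $G$ and $P'G$, and between $PG$ and $P'G$. Then $\theta\le\alpha+\beta\le\pi$, and the scalar product to be bounded is
\[1-\cos^2\alpha-\cos^2\beta+\cos\alpha\cos\beta\cos\theta\ \ge\ -\sin\alpha\sin\beta\cos(\alpha+\beta)\ \ge\ -c\sin\alpha\sin\beta .\qedhere\]
\end{proof}

We will apply this lemma conditionally on an outline. The conditional inequalities integrate by the Cauchy--Schwarz inequality.

\subsection{Three consecutive steps}

\begin{proof}[Proof of Lemma \ref{bulk}]
Condition on $\Delta/\{t,t+1,t+2\}$. The law of the filling is given by Lemma \ref{filling}. Let $\phi$ be a function of the filling with its last two steps contracted, and $\gamma$ a function of the filling with its first two steps contracted. By Lemma \ref{angle}, it is enough to show that
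\[B=\E\big[2\phi\gamma-\tfrac12\phi^2-\tfrac12\gamma^2\big]\]
is nonpositive on a hyperplane. We drop positive normalizing factors. There are four cases.

\textbf{Three components.} The three steps come in uniform order. The function $\phi$ takes a value $\phi_i$ when component $i$ comes first, and $\gamma$ takes a value $\gamma_i$ when it comes last. Then
\[6B=2\Big(\sum_i\phi_i\Big)\Big(\sum_i\gamma_i\Big)-\sum_i(\phi_i+\gamma_i)^2 ,\]
which is nonpositive when $\sum\phi_i=0$.

\textbf{Two components.} One component has two steps, with a random filling $r$. The lone step is independently first, second or third, with equal probabilities. The function $\phi$ equals a constant $\phi_0$ if the lone step is first, and $\phi(r)$ otherwise. Likewise $\gamma$ equals $\gamma_0$ if the lone step is last, and $\gamma(r)$ otherwise. Writing bars for averages over $r$, we have
\[3B=-\overline{(\phi-\gamma)^2}+2\phi_0\bar\gamma+2\gamma_0\bar\phi-\tfrac12(\phi_0^2+\gamma_0^2).\]
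When $\gamma_0=-\phi_0$, this is at most $-(\bar\phi-\bar\gamma+\phi_0)^2$.

\textbf{One component without a cycle.} There are five legs. Let $x_1,\dots,x_5$ be their lengths, counted positively for incoming legs and negatively for outgoing legs, so that $\sum x_i=0$. For a pair $u=\{i,j\}$ put $x_u=x_i+x_j$.

A trivalent tree on the five legs is given by two disjoint pairs $u,w$, that is, by an edge of the Petersen graph. It has a node carrying $u$, a node carrying $w$ and a middle node. The tube between the node $u$ and the middle node has length $|x_u|$, and points to the middle node if $x_u>0$. A filling is such a tree with a compatible order of its nodes, and has weight $|x_ux_w|$.

If $x_u>0$, then $\phi$ has the same value on all fillings whose first step is $u$. Call it $z_u$. If $x_u<0$, let $z_u$ be the value of $\gamma$ on the fillings whose last step is $u$. Put $Z_u=|x_u|z_u$.

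If $x_u$ and $x_w$ have opposite signs, the tree has one order. It contributes $|x_ux_w|(2z_uz_w-\frac12z_u^2-\frac12z_w^2)$ to $B$. If they have the same sign, the tree has two orders, and one of the two functions takes a common value $h$ on both. The contribution is then
\[|x_ux_w|\big(2h(z_u+z_w)-h^2-\tfrac12z_u^2-\tfrac12z_w^2\big)\le|x_ux_w|\big(2z_uz_w+\tfrac12z_u^2+\tfrac12z_w^2\big).\]
In both cases the contribution is at most $2Z_uZ_w+\frac12x_ux_w(z_u^2+z_w^2)$. The three pairs $w$ disjoint from $u$ satisfy $\sum_wx_w=-2x_u$. Therefore
\[B\le Z^{\mathsf T}(A-\mathrm{Id})Z,\]
where $A$ is the adjacency matrix of the Petersen graph. Its eigenvalues are $3$, $1$ and $-2$, and the first is simple with constant eigenvector. So $B\le0$ when $\sum Z_u=0$.

\textbf{One component with a cycle.} There are three legs. The weights of Lemma \ref{filling} are invariant under time reversal. So we may assume that there is one incoming leg, of length $x$, and two outgoing legs, of lengths $y_1\ge y_2$. The fillings are the following, for $0<a<x$, $i\in\{1,2\}$ and $0<b<y_i$.
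\begin{itemize}
\item[(I)] Cut $x$ into $a$ and $x-a$, join these, and cut the result into $y_1$ and $y_2$. The weight is $\frac12xa(x-a)\,da$.
\item[(II$_i$)] Cut $x$ into $y_1$ and $y_2$, cut $y_i$ into $b$ and $y_i-b$, and join these. The weight is $\frac12y_ib(y_i-b)\,db$.
\item[(III$_i$)] Cut $x$ into $b$ and $x-b$, cut $x-b$ into $y_i-b$ and $y_{3-i}$, and join $b$ with $y_i-b$. The weight is $b(x-b)(y_i-b)\,db$.
\end{itemize}
The factors $\frac12$ appear because the first two families are listed twice.

The function $\phi$ equals $\phi(a)$ on (I), $\phi(b)$ on (III$_i$), and a constant $s_i$ on (II$_i$), where $\phi(a)=\phi(x-a)$. The function $\gamma$ equals a constant $s_0$ on (I), and $\gamma_i(b)=\gamma_i(y_i-b)$ on (II$_i$) and (III$_i$). Put
\[U(a)=\frac{a(x-a)}x\phi(a),\quad V_i(b)=\frac{b(y_i-b)}{y_i}\gamma_i(b),\quad S_0=x^2s_0,\quad S_i=y_i^2s_i .\]
We claim that
\begin{equation}\label{torus}
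\begin{split}
B=&-\sum_{i=1}^2\int_0^{y_i}\frac{xy_i}b(U-V_i)^2\,db+S_0\int_0^xU+\sum_{i=1}^2S_i\int_0^{y_i}V_i\\
&-\frac1{24}(S_0^2+S_1^2+S_2^2).
\end{split}
\end{equation}
All the terms are read directly from the weights, except those in $V_i^2$ and $U^2$. In $B$, these have coefficients
\[-\frac{y_i^2}{b(y_i-b)}\Big(\frac{y_i}4+\frac{x-b}2\Big)\qquad\text{and}\qquad-\frac{x^2}{a(x-a)}\Big(\frac x4+\frac12\sum_i(y_i-a)_+\Big).\]
The first has the same symmetrization under $b\mapsto y_i-b$ as $-xy_i/b$. The second has the same symmetrization under $a\mapsto x-a$ as $-\sum_i\mathbf 1_{a<y_i}xy_i/a$. Indeed, for both expressions, the values at $a$ and $x-a$ add up to $-x^2/a$ when $a<y_2$, and to $-x^2y_1/(a(x-a))$ when $y_2<a<y_1$. This proves \eqref{torus}.

Consider the hyperplane $xS_0+y_1S_1+y_2S_2=0$. On it we can write $S_1=-S_0-\lambda y_2$ and $S_2=-S_0+\lambda y_1$ for a real number $\lambda$. Define
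\[\theta_1(b)=S_0+\lambda(x-2b),\qquad\theta_2(b)=S_0-\lambda(x-2b).\]
The symmetry of $V_i$ gives $\int_0^{y_i}\theta_iV_i=-S_i\int_0^{y_i}V_i$. The symmetry of $U$ gives
\[\int_0^{y_1}\theta_1U+\int_0^{y_2}\theta_2U=\int_0^x\theta_1U=S_0\int_0^xU .\]
So the terms of \eqref{torus} that are linear in $U$ and $V_i$ add up to $\sum_i\int_0^{y_i}\theta_i(U-V_i)$. Completing the squares, we find
\[B\le\sum_{i=1}^2\int_0^{y_i}\frac{b\,\theta_i(b)^2}{4xy_i}\,db-\frac1{24}(S_0^2+S_1^2+S_2^2).\]
Both terms on the right are equal to $\frac1{24}\big(3S_0^2+2S_0\lambda(y_2-y_1)+\lambda^2(y_1^2+y_2^2)\big)$. Hence $B\le0$.
\end{proof}

\subsection{The two ends}

\begin{proof}[Proof of Lemma \ref{ends}]
We first treat $t=0$. Put $\xi=D_0G$ and $\eta=D_1G$. The number of joins among steps $1$ and $2$ is unaffected by $P_0$ and $P_1$, so we treat its values separately. If there is no join, then $\xi=0$.

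\textbf{One join.} Condition on $\Delta/\{1,2\}$. The function $\xi$ vanishes unless the join comes first, and at most one filling has this property. If there is none, then $\xi=0$. Otherwise let $p$ be its conditional probability. Then $\|D_1\xi\|^2=(1-p)\|\xi\|^2$, so
\[|\langle\xi,\eta\rangle|=|\langle D_1\xi,\eta\rangle|\le\sqrt{1-p}\,\|\xi\|\|\eta\| .\]
The left side of \eqref{strict} is therefore at least $(2p-1)\|\xi\|^2$.

If the two steps lie in different components of the filling, then $p=\frac12$ and $\kappa=0$. Otherwise there are two incoming legs $x_1,x_2$ and two outgoing legs $y_1,y_2$. Let $X=x_1+x_2$. The filling that starts with the join has weight $X$. The other two have total weight
\[|x_1-y_1|+|x_1-y_2|=X-2\min(x_1,x_2,y_1,y_2).\]
So $2p-1\ge\min(x_1,x_2,y_1,y_2)/X$. This is nonnegative, and it is at least $\kappa$ since $x_1,x_2\ge\frac12$.

\textbf{Two joins on four sources.} Condition on $\Delta/\{1,2\}$ with the lengths of these sources forgotten. The order of the two joins, and the two splittings $a,b$ of their outputs, are independent and uniform. A function $\phi$ fixed by $P_0$ equals $\phi_1(a)$ or $\phi_2(b)$, according to which join comes second. If $\phi$ is centred, then
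\[\|P_1\phi\|^2=\tfrac14(\Var\phi_1+\Var\phi_2)\le\tfrac12\|\phi\|^2 .\]
Lemma \ref{angle} applies with $c^2=\frac12$. This also gives \eqref{strict}, since $\kappa=0$.

\textbf{Two joins on three sources.} Condition in the same way. The three lengths are $i+\frac12$, $j+\frac12$, $l+\frac12$, where $(i,j,l)$ is uniform among the $N$ triples of nonnegative integers with a given sum $L$. Let $X=L+\frac32$. By Lemma \ref{filling}, the source of length $l+\frac12$ is joined last with probability $(L+1-l)/(2X)$.

A function of $\cH$ fixed by $P_0$ depends only on the length of the source joined last, because it is invariant under renumbering. Write it $\phi(l)$, and put $\psi_l=(L+1-l)\phi(l)$. Then $P_1\phi=(\psi_i+\psi_j+\psi_l)/(2X)$, and
\[\|\phi\|^2=\frac3{2XN}\sum_l\psi_l^2,\qquad\|P_1\phi\|^2=\frac3{4X^2N}\Big(\sum_l(L+1-l)\psi_l^2+2\sum_{i+l\le L}\psi_i\psi_l\Big).\]
Summing $(\psi_i+\psi_j+\psi_l)^2\ge0$ over the triples of $\{0,\dots,L\}^3$ with sum $2L+1$ gives
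\begin{equation}\label{triple}
\sum_ll\,\psi_l^2+2\sum_{i+l>L}\psi_i\psi_l\ge0 .
\end{equation}
On the hyperplane $\sum\psi_l=0$, it follows that $2\sum_{i+l\le L}\psi_i\psi_l\le\sum_ll\psi_l^2$. Hence
\[\|P_1\phi\|^2\le\frac{L+1}{2X}\|\phi\|^2=\Big(\frac12-\frac1{4X}\Big)\|\phi\|^2 .\]
Lemma \ref{angle} applies with $c^2=\frac12-\frac1{4X}$. The left side of \eqref{strict} is then at least $(1-2c^2)\|\xi\|^2=\|\xi\|^2/(2X)\ge\kappa\|\xi\|^2$.

\textbf{The other end.} For $t=n-1$ we reverse time, which exchanges joins with cuts and sources with sinks. The only difference is that the lengths of the sinks are continuous, and this matters only in the last case. There we put $\psi(l)=(X-l)\phi(l)$ for $0<l<X$, and the sums become integrals. Integrating over the triples of $(0,X)^3$ with sum $2X$ gives the analogue of \eqref{triple}, namely $\int l\psi(l)^2\,dl+2\iint_{i+l>X}\psi(i)\psi(l)\,di\,dl\ge0$. The same computation then yields $c^2=\frac12$.
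\end{proof}

\subsection{Fixed functions}

\begin{proof}[Proof of Lemma \ref{fixed}]
Exchanging the numbers of chords $t$ and $t+1$ preserves $\mathbb P$. It also preserves $\Delta/\{t,t+1\}$, since it changes the circles at no time other than $t$. So a function fixed by $P_t$ is invariant under this exchange. A function fixed by $P_n$ depends on the last chord only through the circles at time $n-1$ that contain its ends.

Suppose that $G$ is fixed by $P_2,\dots,P_n$. Any of the chords $2,\dots,n$ can be numbered last, so $G$ is locally independent of the position of each of their ends. If step $1$ is a join, the ends of chord $1$ lie on different initial circles, and rotating these circles does not change $G$. So $G$ is almost everywhere constant on each connected set of configurations with given $(\ell_i)$ and given numbered map. This proves the first claim.

If $G$ is fixed by all the projections, every chord can be numbered last, and $G$ depends only on $(\ell_i)$ and on the map with numbered vertices. A slide of an end of the last chord keeps this end on the same circle at time $n-1$. So $G$ is invariant under slides, and by Lemma \ref{connected} it depends only on $(\ell_i)$. Any two sources can be the inputs of step $1$, so $P_0G=G$ shows that $G$ is unchanged when length is transferred from one source to another. Hence $G$ is constant.
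\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec:main}

Let $F$ be a function on $\cM(v,n,f)$, which we view as a function of the configuration. Let $\delta(M)$ be the largest value of $|F(M')-F(M)|$ over the maps $M'$ that are one slide away from $M$. Put $G=\E[F\mid\Delta]$, which belongs to $\cH$. By Proposition \ref{gap},
\begin{equation}\label{split}
\Var F\le\|F-G\|^2+Cn^7\sum_{t=0}^n\|D_tG\|^2 .
\end{equation}
We bound each term by a multiple of $\E[\delta^2]$.

\begin{lem}\label{flux}
We have $\|F-G\|^2\le80n^7\,\E[\delta^2]$.
\end{lem}

\begin{proof}
Given $\Delta$, the angles are independent by Lemma \ref{twists}. So $\|F-G\|^2$ is at most the sum, over the inner tubes, of the expected variance of $F$ along a full twist. We index the tubes by the step $t$ that creates them and, for a cut, by ``shorter'' or ``longer''. There are at most $2n$ indices.

Fix an index, and let $\ell\le5n^2$ be the length of the tube. Twisting at unit speed is a measure-preserving flow of period $\ell$. The map changes only when a moving end reaches an end of one of the first $t$ chords and jumps to the other end. Such an \emph{event} is a forward slide. Almost surely the events occur at distinct times, and there are at most $2t\cdot2(n-t)\le n^2$ of them in a period.

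Let $J$ be the sum of $\delta^2$ over the maps just before the events of one period, and let $J_\varepsilon$ be the same sum over the time interval $[0,\varepsilon]$. By the Cauchy--Schwarz inequality, the variance of $F$ along the orbit is at most $n^2J$. By stationarity, $\E[J]=\E[\ell J_\varepsilon]/\varepsilon$.

An event before time $\varepsilon$ requires a corner shorter than $\varepsilon$. Given the map, this has probability at most $8n^2\varepsilon$ by Lemma \ref{law}. Two events require two such corners, which has probability $O(\varepsilon^2)$, and $\ell J_\varepsilon$ is bounded for $\varepsilon\le1$. Letting $\varepsilon\to0$, we get $\E[J]\le40n^4\E[\delta^2]$.
\end{proof}

\begin{lem}\label{swap}
For $1\le t\le n-1$, we have $\|D_tG\|\le2\|F-G\|$.
\end{lem}

\begin{proof}
Let $s$ exchange the numbers of chords $t$ and $t+1$. It is a measure-preserving involution and $F\circ s=F$, so $\|G-G\circ s\|\le2\|F-G\|$. It remains to show that $\Var G\le\E[(G-G\circ s)^2]$ conditionally on $\Delta/\{t,t+1\}$. The fillings before and after $s$ form an exchangeable pair. We go through the possible outlines.
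\begin{itemize}
\item If there are two components, then $s$ exchanges the two fillings, and the claim is clear.
\item If there are three incoming legs and one outgoing leg, or the reverse, there are three fillings, and $s$ always changes the filling. The transition matrix is reversible and has trace $0$. Its two nontrivial eigenvalues add up to $-1$ and are at least $-1$, so they are nonpositive. The claim follows.
\item If there are two incoming and two outgoing legs, then $s$ turns every filling that starts with a cut into the unique filling $r_0$ that starts with a join. So $\E[(G-G\circ s)^2]\ge\E[(G-G(r_0))^2]\ge\Var G$.
\item If there is one leg on each side, the two chords are uniform crossing chords of one circle. Scale its length to $1$. The filling is determined by the length of the shorter arc of the first chord. The shorter arcs $(a,a')$ of the two chords have density $24\min(a,a')$ on $(0,\frac12)^2$, with marginals $12a(1-a)$. This density is at least $\frac23$ times the product of its marginals. So $\E[(G-G\circ s)^2]\ge\frac43\Var G$.\qedhere
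\end{itemize}
\end{proof}

\begin{lem}\label{last}
For $t=0$ and $t=n$, we have $\|D_tG\|^2\le Cn^4\,\E[\delta^2]$.
\end{lem}

\begin{proof}
Consider the maps with numbered and oriented edges for which step $n$ is a cut. Put two of them in the same class if deleting edge $n$ gives the same map, with the same face containing that edge. A class has at most $4n^2$ elements. It is connected by slides and reversals of edge $n$.

Let $\tilde F$ be the average of $F$ over the class if step $n$ is a cut, and $\tilde F=F$ otherwise. On a class, $|F-\tilde F|$ is at most the sum of $\delta$ over the class. By the Cauchy--Schwarz inequality and Lemma \ref{law}, $\|F-\tilde F\|^2\le Cn^4\E[\delta^2]$.

When step $n$ is a cut, $\tilde F$ depends only on the first $n-1$ chords and on the circle that is cut. By Lemma \ref{twists}, $\E[\tilde F\mid\Delta]$ is therefore fixed by $P_n$. Hence
\[\|D_nG\|\le\|G-\E[\tilde F\mid\Delta]\|\le\|F-\tilde F\| .\]

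For $t=0$ we use the dual classes. When step $1$ is a join, we contract edge $1$ and remember the resulting vertex. Since slides are self-dual, these classes have the same size bound and are connected in the same way. The class depends only on the circles at time $1$, the one just created being marked, and on the positions of the later chords on them. Given $\Delta$, the law of these data does not depend on how the input length of step $1$ is split. So $\E[\tilde F\mid\Delta]$ is fixed by $P_0$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{split} and Lemmas \ref{flux}, \ref{swap} and \ref{last}, we have $\Var F\le Cn^{15}\E[\delta^2]$. By Lemma \ref{law}, the same inequality holds under $\pi$, with another constant. The walk performs each given slide with probability at least $1/(8n)$, so $\E_\pi[\delta^2]\le16n\,\cE(F)$.
\end{proof}

\section{The case of triangulations}\label{sec:tri}

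We work with the duals of triangulations, which are the cubic maps of genus $g$ with $2k$ vertices and $3k$ edges. A flip contracts a non-loop edge and expands the resulting vertex in the other way. We apply Theorem \ref{main} with
\[n=1000k^3,\qquad v=n-k,\qquad f=k+2-2g .\]

For $M\in\cM(v,n,f)$, repeatedly delete the vertices of degree $1$, and then erase the vertices of degree $2$. The result is the \textbf{kernel} $H(M)$, also called the scheme (see \cite{CMS}). It has genus $g$, minimum degree at least $3$, and $3k-j$ edges, where $j=\sum_w(\deg w-3)$. We call $j$ the \textbf{defect}.

To rebuild $M$ from its kernel, we replace each edge by a path and graft plane trees on both of its sides. If $T(z)$ is the Catalan series, each edge of the kernel thus contributes
\[y(z)=\frac{zT^2}{1-zT^2}=\frac12\Big(\frac1{\sqrt{1-4z}}-1\Big).\]
So under $\pi$, a kernel $H$ with $m$ edges has probability proportional to $c_m/|\Aut H|$, where $c_m=[z^n]y^m$.

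\begin{lem}\label{defect}
For $0\le j<3k$, we have $c_{3k-j}\le10k\,(12k)^{-j}c_{3k}$.
\end{lem}

\begin{proof}
From $zy'=y(1+y)(1+2y)$ we get $(n-m)c_m=3m\,c_{m+1}+2m\,c_{m+2}$. Put $b_m=(12k)^{-m}c_m$. For $m\le3k$ we have $n-m\ge997k^3$ and $3m(12k)+2m(12k)^2\le972k^3$. So $b_m\le\max(b_{m+1},b_{m+2})$, and by induction $b_m\le\max(b_{3k},b_{3k+1})$. The recurrence at $m=3k$ also gives $c_{3k+1}\le\frac n{9k}c_{3k}$, hence $b_{3k+1}\le10k\,b_{3k}$.
\end{proof}

A \textbf{resolution} of $H$ is a cubic map from which $H$ is obtained by contracting a forest. Resolving a vertex of degree $d$ amounts to triangulating a $d$-gon. So a kernel of defect $j$ has at most $4^j$ resolutions, and they are connected by flips. A cubic map is a resolution of at most $\binom{3k}j$ kernels of defect $j$.

\begin{lem}\label{common}
If $M$ and $M'$ differ by a slide, then $H(M)$ and $H(M')$ have a common resolution.
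\end{lem}

\begin{proof}
Stop the slide halfway: subdivide the edge along which the half-edge travels, and attach the half-edge to the new vertex. This gives a map $M^+$ such that $M$ and $M'$ are each obtained by contracting one non-loop edge of $M^+$. Such a contraction either leaves the kernel unchanged or contracts one of its non-loop edges. So any resolution of $H(M^+)$ will do.
\end{proof}

Let $\mathcal T$ be the set of rooted cubic maps under consideration, and let $\phi$ be a function on $\mathcal T$. For $R\in\mathcal T$, let $\delta(R)$ be the largest change of $\phi$ under one flip of $R$. For an unrooted cubic map $K$, let $\eta(K)$ be the oscillation of $\phi$ over the rootings of $K$ and their images under one flip.

\begin{lem}\label{root}
We have $\sum_K\eta(K)^2\le Ck\sum_{R\in\mathcal T}\delta(R)^2$.
\end{lem}

\begin{proof}
Call a flip \emph{near} if it concerns the root edge or an edge sharing a vertex with it. Near flips define a graph of bounded degree on $\mathcal T$. We claim that a bounded number of near flips suffices to reverse the root, or to move it to an edge sharing a vertex with it.

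A non-loop root is reversed by flipping it twice. If two non-loop edges share exactly one vertex, flipping them alternately five times exchanges them (the pentagon relation). If two edges are parallel, then since $k\ge2$ a third edge shares exactly one vertex with each of them. Finally, flipping the edge adjacent to a loop makes these two edges parallel. We can then move the root between them, with either orientation, and flip back. This proves the claim.

Let $\delta^*(R)$ be the maximum of $\delta$ over a ball of suitable bounded radius around $R$ for near flips. By the claim, $\eta(K)$ is at most $C$ times the sum of $\delta^*$ over the rootings of $K$, of which there are at most $6k$. The lemma follows from the Cauchy--Schwarz inequality and from $\sum_R\delta^*(R)^2\le C\sum_R\delta(R)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tri}]
For each kernel $H$, choose a rooting $R_H$ of one of its resolutions, and put $F(M)=\phi(R_{H(M)})$. Let $o(H)$ be the oscillation of $\phi$ over all rootings of all resolutions of $H$. The resolutions are connected by flips, so if $H$ has defect $j$,
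\[o(H)^2\le4^j\sum_{K\text{ resolving }H}\eta(K)^2 .\]
By Lemma \ref{common}, $|F(M)-F(M')|\le o(H(M))+o(H(M'))$ for every slide. Hence $\cE(F)\le2\E_\pi[o(H(M))^2]$.

Let $a=\E_\pi F$. We apply Theorem \ref{main} to $F$, keep only the cubic kernels in the variance, and use Lemma \ref{defect}. This gives
\begin{align*}
\sum_{K\text{ cubic}}\frac{(\phi(R_K)-a)^2}{|\Aut K|}&\le Cn^{16}k\sum_K\eta(K)^2\sum_{j\ge0}\binom{3k}j4^j(12k)^{-j}\\
&\le Cn^{16}k\sum_K\eta(K)^2 .
\end{align*}
A cubic map $K$ has $6k/|\Aut K|$ rootings, and on each of them $\phi$ is within $\eta(K)$ of $\phi(R_K)$. With Lemma \ref{root}, we obtain
\[\sum_{R\in\mathcal T}(\phi(R)-a)^2\le Cn^{16}k^2\sum_K\eta(K)^2\le Ck^{51}\sum_{R\in\mathcal T}\delta(R)^2 .\]
The last sum is at most $Ck|\mathcal T|$ times the Dirichlet form of $\phi$ for the flip walk. So the relaxation time is at most $Ck^{52}$.
\end{proof}

\end{document}
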